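\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\ord}{\mathsf{ord}}
\DeclareMathOperator{\id}{\mathsf{id}}
\DeclareMathOperator{\Tr}{\mathsf{Tr}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\DeclareMathOperator{\dv}{\mathsf{div}}

\title{Categorical enumerative invariants of\\ degenerating Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

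\begin{document}
\maketitle

\begin{abstract}
We bound the poles of the categorical enumerative invariants of a degenerating Calabi--Yau variety, in all genera and all dimensions. If the volume form vanishes to order at most $\theta$ on a semistable model, then the genus $g$, $n$-point invariants have poles of order at most $C\theta(2g-2+n)$, where $C$ depends only on the dimension. In particular they have no poles on a semistable model with trivial canonical bundle. As an application, at a large complex structure limit with such a model, the higher genus B-model potentials of a Calabi--Yau threefold are power series, as predicted by Bershadsky--Cecotti--Ooguri--Vafa. The proof does not use a mirror manifold.
\end{abstract}

\section{Introduction}

\paragraph{{\bf CEI of a degenerating variety.}} Costello~\cite{Cos2} attached enumerative invariants of every genus to a Calabi--Yau category with a splitting of its Hodge filtration. These categorical enumerative invariants (CEI) were made effective in~\cite{CCT,CT} and shown to be Morita invariant in~\cite{AT}. Tu~\cite{Tu} proved that for the ground field they are the Gromov--Witten invariants of a point. For the derived category of a Calabi--Yau variety $X$ they are the proposed definition of the higher genus B-model of~\cite{BCOV}. In that case they depend on
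\begin{itemize}
\item a volume form $\Omega$ on $X$,
\item a splitting $s: HH_*(X)\ra HC^-_*(X)$ of the Hodge filtration.
\end{itemize}
For $n\geq 1$ with $2g-2+n>0$ one obtains scalars
\[ \langle \alpha_1u^{k_1},\ldots,\alpha_nu^{k_n}\rangle_g^{X,\Omega,s},\qquad \alpha_j\in HH_*(X),\quad k_j\geq 0.\]

Physicists compute the B-model from the holomorphic anomaly equations together with conditions at the boundary of the moduli space~\cite{BCOV,HKQ}. The anomaly equations for CEI are the subject of~\cite{ST}. This paper concerns the boundary. The most basic prediction is that the invariants have no pole at a large complex structure limit, for otherwise they could not be generating series of curve counts. This is not visible from the definition. The category of the limiting variety is not smooth, and the homotopies used to define CEI acquire poles.

To state the result, let $R=\kk[[t]]$ and $K=\kk((t))$, with $\kk$ algebraically closed of characteristic zero. Let $X$ be a smooth, projective, geometrically connected variety over $K$ of dimension $d\geq1$ with trivial canonical bundle. A {\sl semistable model} of $X$ is a regular scheme $\cX$, flat and projective over $R$, whose generic fiber is $X$ and whose special fiber $\sum E_i$ is a reduced simple normal crossing divisor. Such a model exists after a finite extension of $K$~\cite{KKMS}. We call it a {\sl Kulikov model} if its canonical bundle is trivial.

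Write $\Omega^p_{\log}$ for the sheaf of relative logarithmic $p$-forms on $\cX$. By Steenbrink's theorem~\cite{Ste,Ill}, its cohomology is free over $R$ and the logarithmic Hodge spectral sequence degenerates. The Hochschild--Kostant--Rosenberg (HKR) map therefore gives lattices
\[ \Lambda:=\bigoplus_{p,q}H^q(\cX,\Omega^p_{\log})\subset HH_*(X),\qquad \Lambda^-:=\mathbb{H}^*\big(\cX,(\Omega^*_{\log}[[u]],ud)\big)\subset HC^-_*(X).\]
They are the canonical extensions of the Hodge bundles. We say that a splitting $s$ is {\sl regular} if $s(\Lambda)\subset\Lambda^-$. We always take $\Omega$ to be a generator of the $R$-module $H^0(\cX,\Omega^d_{\log})$.

\medskip
\noindent{\bf Theorem A.} {\sl Let $\cX$ be a Kulikov model of $X$ and let $s$ be a regular splitting. Then for all $g$, all $k_j$ and all $\alpha_j\in\Lambda$ we have}
\[ \langle \alpha_1u^{k_1},\ldots,\alpha_nu^{k_n}\rangle_g^{X,\Omega,s}\in\kk[[t]].\]

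At a large complex structure limit, the monodromy weight filtration defines a regular splitting. For a threefold with a Kulikov model, Theorem A then says that the potentials have expansions
\[ F_g=\sum_{m\geq0}N_{g,m}\,q^m\qquad(g\geq2)\]
in the mirror coordinate $q$; see Theorem~\ref{thm:lcsl}. The theorem applies equally to degenerations that are not maximal, such as those to a union of two varieties glued along a common anticanonical divisor.

\paragraph{{\bf Arbitrary degenerations.}} Poles are expected when there is no Kulikov model, for example at a conifold point. For any semistable model, write $\dv\Omega=\sum a_iE_i$ and put
\[ \theta:=\max_i a_i.\]
Since $\min a_i=0$, this is the oscillation over the components of $\cX$ of the weight function of~\cite{MN}. It vanishes exactly when $\cX$ is a Kulikov model. Theorem A is the case $\theta=0$ of the following result.

\medskip
\noindent{\bf Theorem B.} {\sl Let $\cX$ be any semistable model of $X$ and let $s$ be a regular splitting. Then for all $g$, all $k_j$ and all $\alpha_j\in\Lambda$ we have}
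\[ \ord_t\,\langle \alpha_1u^{k_1},\ldots,\alpha_nu^{k_n}\rangle_g^{X,\Omega,s}\;\geq\;-100\,(d+1)^2\cdot\theta\cdot(2g-2+n).\]

Thus in every degeneration, one rescaling of the genus parameter by a power of $t$ removes the poles in all genera at once.

\begin{remark}
The genus zero model for Theorem A is the regularity of the Hodge filtration and of the Yukawa coupling at the boundary, due to Schmid, Steenbrink and Deligne~\cite{Sch,Ste,Del}. In genus one, Eriksson--Freixas i Montplet--Mourougane~\cite{EFM} determined the asymptotics of the BCOV torsion, which is defined analytically. For elliptic curves, regularity at the cusp can be read off from the genus one CEI computed in~\cite{CT1}, and from Li's computation~\cite{Li} of the Costello--Li theory. We know of no earlier bound on the poles of CEI of a general Calabi--Yau variety.
\end{remark}

\begin{remark}
Two further predictions are not proved here. We do not compute the constant terms $N_{g,0}$, which should be the constant map contributions of the mirror. Also, the constant $100(d+1)^2$ is far from optimal. The poles predicted at a conifold point suggest that it can be replaced by $1$.
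\end{remark}

\paragraph{{\bf Torsion and base change.}} Tu's formula~\cite{Tu} for the fundamental class of $\overline{M}_{g,n}$ divides it into string vertices and discs attached to the nodes. The Feynman sum for CEI is divided in the same way. We show that on a suitable model over $R$ the vertices have no poles, while the poles of the discs are bounded by the torsion in Hochschild homology.

For a Kulikov model this torsion is usually not zero. However, it is killed by a power of $t$ which depends only on $d$. So the pole order of each invariant is bounded by a constant that is {\sl independent of the family}. Replacing $t$ by $t^{1/N}$ multiplies the pole order by $N$, and a toroidal resolution gives a new Kulikov model. The pole order must therefore be zero. The idea of removing a bounded error by ramification is borrowed from Faltings' almost mathematics~\cite{Fal}.

When $\theta>0$, the Serre pairing on $\cX$ is not perfect. We restore it by gluing two copies of $\cX$ along an anticanonical divisor supported in the special fiber. This step was suggested by the relation between anticanonical sections and field theories in~\cite{KTV}.

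\paragraph{{\bf Organization of the paper.}} Section~\ref{sec:poles} bounds the poles of the Feynman sum in terms of torsion. Section~\ref{sec:cyclic} constructs a cyclic model over $R$, and Section~\ref{sec:log} bounds the torsion in its Hochschild homology. Theorems A and B are proved in Section~\ref{sec:base}. Section~\ref{sec:lcsl} treats large complex structure limits.

\paragraph{{\bf Notations and Conventions.}} All algebras are $\mathbb{Z}$-graded, and all splittings preserve degrees. Hochschild chains are graded homologically, with $u$ in degree $-2$ and $H^q(\Omega^p)$ in degree $p-q$. We suppress the shift by $d$, since signs play no role in our estimates. We write $\chi:=2g-2+n$. A linear map $f$ between $K$-vector spaces with given $R$-lattices has {\sl pole order at most $m$} if $t^mf$ preserves the lattices.

\section{Poles of the Feynman sum}\label{sec:poles}

In this section we recall the formula which computes CEI. We then estimate its poles for an algebra defined over $R$.

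\paragraph{{\bf Recollections on CEI.}} Let $A$ be a smooth, finite dimensional, strictly unital cyclic $A_\infty$ algebra over $K$. Let $(L,b,B)$ be its reduced Hochschild complex and $\langle-,-\rangle$ the chain level Mukai pairing. Put $L_+=L[[u]]$ and $L_-=L((u))/uL[[u]]$, both with differential $b+uB$.

A {\sl splitting} is a section $s$ of $H_*(L_+)\ra H_*(L)$ which takes the Mukai pairing to the higher residue pairing. A {\sl lift} of $s$ is a chain map
\[ S=\id+S_1u+S_2u^2+\cdots:(L,b)\ra(L_+,b+uB)\]
inducing $s$. Let $T=\id+T_1u+\cdots$ be the inverse series, and put $P_{ij}=\sum_{l=0}^jS_lT_{i+j+1-l}$. The edges of the Feynman sum are built from the operators
\begin{align*}
H&:L_-\otimes L_-\ra K, & H(xu^{-i},yu^{-j})&=(-1)^j\langle P_{ij}x,y\rangle,\\
F&:L_-\ra L_+, & F(xu^{-i})&=-\textstyle\sum_jP_{ij}(x)u^j,\\
\Theta&:L_-\ra L_+, & \Theta(\textstyle\sum_i x_iu^{-i})&=Bx_0.
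\end{align*}
The symmetrization $H^{\sf sym}$ of $H$ is the operator by which the disc at a node acts in~\cite[Section 2]{Tu}. Because $s$ respects the pairings, $H-H^{\sf sym}$ is exact. One chooses a functional $\delta$ on $L_-\otimes L_-$ with $[b+uB,\delta]=H-H^{\sf sym}$.

We use the main theorem of~\cite{CT} in the following form. The values of the coefficients will not matter.

\begin{Theorem}[C\u ald\u araru--Tu]\label{thm:CT}
Choose $S$ and $\delta$, and represent the $\alpha_j$ by cycles in $L$. Then $\langle \alpha_1u^{k_1},\ldots,\alpha_nu^{k_n}\rangle_g^{A,s}$ is a finite $\mathbb{Q}$-linear combination of contractions along connected stable graphs of type $(g,n)$. Each half-edge or leg is an input or an output of its vertex, and the tensors are as follows.
\begin{enumerate}
\item[(a)] A vertex of genus $g'$ with $k\geq1$ inputs and $l$ outputs carries the operator $L_+^{\otimes k}\ra L_-^{\otimes l}$ defined by the combinatorial string vertex $\widehat{\mathcal V}_{g',k,l}$.
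\item[(b)] An edge joining two outputs carries $H^{\sf sym}$ or $\delta$. An edge joining an output to an input carries $F$ or $\Theta$.
\item[(c)] The first leg is an input and carries $S(\alpha_1)u^{k_1}$. For $j\geq2$, the $j$-th leg is an output, to which one applies $T$ and then the residue pairing with $\alpha_ju^{k_j}$.
\end{enumerate}
\end{Theorem}

The chain $\widehat{\mathcal V}_{g',k,l}$ of~\cite{CCT} is a rational linear combination of ribbon graphs, each multiplied by a monomial $\prod_hu_h^{-i_h}$. Here $h$ runs over the inputs and outputs. At an input the operator reads the coefficient of $u^{i_h}$, and at an output it produces a multiple of $u^{-i_h}$. The chain has degree $6g'-7+3k+2l$ and ribbon graphs have non-negative degree, so
\begin{equation}\label{eq:exponent}
\sum_h i_h\leq\tfrac32(2g'-2+k+l).
\end{equation}
A ribbon graph acts on given Hochschild chains by a finite signed sum of contractions of the products $m_j$, the unit, the cyclic pairing and its inverse~\cite{Cos1,WW}. The Mukai pairing is a rational combination of such operations.

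\paragraph{{\bf CEI of a variety.}} Let $Y$ be smooth and projective over $K$, of pure dimension $d\geq1$, with a volume form $\Omega$. Let $G$ be a generator of $\Perf(Y)$. The invariants of $(Y,\Omega,s)$ are those of a unital cyclic model of ${\sf RHom}(G,G)$ whose Calabi--Yau class is the Serre trace of $\Omega$. By Amorim--Tu~\cite{AT}, they depend neither on $G$ nor on the model. No further data is needed here: since $HH_i(Y)=0$ for $|i|>d$, the form $\Omega$ has a unique lift to $HC^-_d(Y)$, and the unitality condition of~\cite{AT} holds for degree reasons.

We record three consequences of Theorem~\ref{thm:CT}.
\begin{itemize}
\item[(C1)] CEI are compatible with extension of the field $K$.
\item[(C2)] Replacing $\Omega$ by $\lambda\Omega$ multiplies the invariants by $\lambda^{-\chi}$. Indeed, counting pairings and inverse pairings shows that a vertex operator is multiplied by $\lambda^{2-2g'-k-l}$, while the edge and leg tensors do not change.
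\item[(C3)] If $Y=Y_1\sqcup Y_2$, $s=s_1\oplus s_2$ and all $\alpha_j\in HH_*(Y_1)$, then the invariants are those of $Y_1$. Indeed, by~\cite{AT} we may use a cyclic category with two objects and no morphisms between them. All tensors can then be chosen block diagonal, and the graphs are connected.
\end{itemize}

\paragraph{{\bf The estimate.}} Now let $A$ be a strictly unital cyclic $A_\infty$ algebra over $R$. Assume that it has a finite basis containing the unit, that its pairing is perfect over $R$, and that $A_K$ is smooth. Its reduced Hochschild complex $C$ over $R$ is a complex of free modules, and a lattice in the complex $L$ of $A_K$. The operators $b$ and $B$, the Mukai pairing and all ribbon graph operations preserve this lattice.

Let $M$ be a mixed complex over $R$ whose homology is free of finite rank and vanishes outside the degrees $[-d,d]$. Let $\varphi:C\ra M$ be a morphism in the derived category of mixed complexes, and suppose that
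\begin{equation}\label{eq:cone}
t^c\cdot H_*({\sf Cone}\,\varphi)=0.
\end{equation}
For $N=L$ or $N=M$, the homology of $N[[u]]$ vanishes above degree $d$. So in each degree it agrees with the homology of $N[u]/u^m$ for large $m$. In particular
\begin{equation}\label{eq:truncate}
H_i(N[[u]])=H_i(N[u]/u^{d+1})\qquad\text{for } i\geq-d.
\end{equation}
Thus $\varphi$ identifies $H_*(L)$ with $H_*(M)\otimes K$, and $H_*(L_+)$ with $H_*(M[[u]])\otimes K$.

\begin{Theorem}\label{thm:estimate}
Let $s$ be a splitting of $A_K$ which is induced by an $R$-linear section of $H_*(M[[u]])\ra H_*(M)$. Then for $\alpha_j\in H_*(M)$,
\[ \ord_t\,\langle \alpha_1u^{k_1},\ldots,\alpha_nu^{k_n}\rangle_g^{A_K,s}\geq-8(d+1)\,c\,\chi.\]
\end{Theorem}

Put $e:=(d+1)c$. We first construct a contraction of $L$, and then $S$ and $\delta$, with controlled poles.

By~\eqref{eq:cone}, the kernel and cokernel of $H_*(C)\ra H_*(M)$ are killed by $t^c$. The kernel is the torsion submodule. Submodules of free $R$-modules are free, so we can write
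\[ C=C_0\oplus Z\oplus D.\]
Here $C_0\oplus Z$ is the module of cycles, $Z$ consists of the cycles whose class is torsion, and $C_0$ is identified with a lattice
\begin{equation}\label{eq:C0}
t^cH_*(M)\subset C_0\subset H_*(M).
\end{equation}
The map $b:D\ra Z$ is injective and its cokernel is killed by $t^c$. Let $h:L\ra L$ be its inverse on $Z_K$, and zero on the other two summands. Let $\pi$ be the projection to $C_0$. Then $h$ has pole order at most $c$, and
\[ bh+hb=\id-\pi.\]

\begin{Lemma}\label{lem:lift}
The splitting $s$ has a lift $S$ such that $S_j$ and $T_j$ have pole order at most $ej$.
\end{Lemma}

\begin{proof}
On $Z\oplus D$ put $S=\id+uBh$. This is a chain map, since $bh+hb=\id$ there.

For $x\in C_0$ put $x_0=x$ and $x_{j+1}=-hBx_j$. We claim that $S^0(x):=\sum x_ju^j$ is a cycle in $L_+$. Suppose that $bx_{i+1}+Bx_i=0$ for $i<j$. Then $Bx_j$ is a cycle of $L_+$, and $u^{j+1}Bx_j$ is the boundary of $x_0+\cdots+x_ju^j$. Multiplication by $u$ is injective on $H_*(L_+)$, because a splitting exists. Hence $Bx_j$ is a boundary in $L_+$, and so in $L$. This gives $bx_{j+1}=-bhBx_j=-Bx_j$, which proves the claim. The map $x\mapsto x_j$ has pole order at most $cj$.

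Next we compare $S^0$ with $s$. Let $x\in C_0$ be homogeneous, so that its degree is at least $-d$. Modulo $u^{d+1}$, the cycle $t^{cd}S^0(x)$ has coefficients in $C$. By~\eqref{eq:truncate}, the class of $S^0(x)$ lies in $t^{-cd}H_*(M[[u]])$. The section $s$ extends to an isomorphism $H_*(M)[[u]]\cong H_*(M[[u]])$. So we can write
\[ [S^0(x)]=\sum_{j\geq0}u^js(U_jx),\qquad U_0=\id,\quad U_jx\in t^{-cd}H_*(M).\]
By~\eqref{eq:C0}, each $U_j$ has pole order at most $cd+c=e$ on $C_0$. Put $U=\sum U_ju^j$, and define $S=S^0U^{-1}$ on $C_0$. Then $S$ induces $s$.

The series whose $j$-th coefficient has pole order at most $ej$, and whose constant term is the identity, form a group. This gives the bounds on $S_j$ and $T_j$.
\end{proof}

\begin{Lemma}\label{lem:edges}
With this lift, $\delta$ can be chosen so that the $(i,j)$-components of $H^{\sf sym}$, $\delta$, $F$ and $\Theta$ all have pole order at most $e(i+j+2)$.
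\end{Lemma}

\begin{proof}
The operator $P_{ij}$ has pole order at most $e(i+j+1)$. This settles $H^{\sf sym}$ and $F$, and $\Theta$ has no pole.

The lift $S$ gives an isomorphism $(L_-,b)\ra(L_-,b+uB)$. The functional $E=(H-H^{\sf sym})\circ(S\otimes S)$ is therefore $b$-exact, and so is each component $E_{ij}:L\otimes L\ra K$. This component has pole order at most $e(i+j+1)$, because $S_l$ lowers the exponent of $u^{-1}$ by $l$ and has pole order at most $el$.

Put $h_2=h\otimes\id+\pi\otimes h$, so that $bh_2+h_2b=\id-\pi\otimes\pi$. An exact functional vanishes on cycles. Hence $E_{ij}=E_{ij}h_2b$, and we may take $\delta=\pm Eh_2(T\otimes T)$. Its $(i,j)$-component has pole order at most $e(i+j+1)+c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Consider one graph in Theorem~\ref{thm:CT}, and one term in each of its string vertices. The numbers $\chi_v=2g(v)-2+n(v)$ of the vertices add up to $\chi$, and $n(v)\leq3\chi_v$. So the graph has at most $\frac32\chi$ edges, and $n\leq3\chi$. By~\eqref{eq:exponent}, the exponents $i_h$ over all half-edges and legs add up to at most $\frac32\chi$.

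The vertices and the rational coefficients have no poles. By Lemma~\ref{lem:edges}, an edge with half-edges $h$ and $h'$ contributes pole order at most $e(i_h+i_{h'}+2)$. At a leg $h$ only the coefficients $S_j$ or $T_j$ with $j\leq i_h$ occur, and these contribute at most $ei_h$. By~\eqref{eq:C0}, each $\alpha_j$ is represented by a cycle in $t^{-c}C$. The total pole order is at most
\[ \tfrac32e\chi+3e\chi+3c\chi\leq8e\chi.\qedhere\]
\end{proof}

\section{Cyclic models over $R$}\label{sec:cyclic}

From now on $\cX$ is a semistable model of $X$. We construct an algebra to which Theorem~\ref{thm:estimate} applies.

\paragraph{{\bf The double.}} Put $\omega=\Omega^d_{\log}$, which is the relative dualizing sheaf of $\cX$. The section
\[ \sigma:=t^\theta\,\Omega^{-1}\in H^0(\cX,\omega^{-1})\]
has divisor $\sum(\theta-a_i)E_i$. Let $y$ be the tautological section on the total space of $\omega^{-1}$, and define the {\sl double}
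\[ Y:=\{\,y(y-\sigma)=0\,\}.\]
It is a finite flat cover of $\cX$, and the direct image of $\cO_Y$ is $\cO_\cX\oplus\omega$. The sections $y=\sigma$ and $y=0$ give a map
\[ \nu:\cX\sqcup\cX\ra Y,\]
which is an isomorphism over $K$. If $\theta=0$, it is an isomorphism over $R$.

The scheme $Y$ is a flat local complete intersection over $R$. By adjunction its dualizing sheaf is trivial. A generator $\Omega_Y$ is given locally by the residue of $\eta\wedge dy/y(y-\sigma)$, where $\eta$ is a generator of $\omega$ used to regard $y$ and $\sigma$ as functions. On the sheet $y=\sigma$ of the generic fiber,
\begin{equation}\label{eq:volume}
\Omega_Y=\pm\sigma^{-1}=\pm t^{-\theta}\Omega.
\end{equation}

\paragraph{{\bf A dg algebra with a trace.}} Choose a very ample line bundle $\mathcal L$ on $\cX$ whose pull-back to $Y$ satisfies $H^q(Y,\mathcal L^j)=0$ for all $q,j\geq1$. Choose $d+1$ sections of $\mathcal L$ with no common zero on the special fiber. They define a finite map $\cX\ra\mathbb{P}^d_R$, and hence covers of $\cX$ and $Y$ by $d+1$ affine open sets.

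The bundle $G=\bigoplus_{j=0}^d\mathcal L^j$ generates $\Perf(Y)$, because it is the pull-back of Beilinson's generator along an affine map. The cohomology of $\mathcal{E}nd(G)$ is free over $R$. Indeed, $H^*(Y,\mathcal L^j)$ is free for $j>0$ by the choice of $\mathcal L$, and for $j<0$ by duality. For $j=0$ it is $H^*(\cX,\cO)\oplus H^*(\cX,\omega)$, which is free by Steenbrink's theorem.

For a sheaf $\mathcal F$ on $Y$, let ${\sf TS}(\mathcal F)$ be the Thom--Sullivan complex of the ordered affine cover~\cite{Nav}. It consists of compatible families of polynomial differential forms on the faces of the $d$-simplex, with values in the sections of $\mathcal F$ over the corresponding intersections. It computes the cohomology of a coherent sheaf, lies in cohomological degrees $[0,d]$, and is compatible with products and their symmetry. So
\[ \cA:={\sf TS}(\mathcal{E}nd(G))\]
is a dg algebra Morita equivalent to $\Perf(Y)$. The matrix trace and the Serre trace of $\Omega_Y$ give a chain map
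\[ \Tr:\cA\ra{\sf TS}(\cO_Y)\ra H^d(Y,\cO_Y)[-d]\ra R[-d]\]
which vanishes on graded commutators. By Grothendieck duality, the pairing $\Tr(ab)$ is perfect on $H^*(\cA)$. The unit is not divisible by $t$, so it is part of a basis of $H^*(\cA)$.

\paragraph{{\bf The Darboux theorem over $R$.}} Over a field, the next statement follows from the Darboux theorem of Kontsevich--Soibelman~\cite[Section 10]{KS} and its unital version in~\cite{AT}. We give the argument to show that it introduces no poles.

\begin{Proposition}\label{prop:darboux}
The module $A=H^*(\cA)$ has a minimal, strictly unital $A_\infty$ structure over $R$ which is quasi-isomorphic to $\cA$ and cyclic for the pairing $\Tr(ab)$. Its Calabi--Yau class is that of $\Tr$.
\end{Proposition}

\begin{proof}
Kadeishvili's induction gives a minimal $A_\infty$ structure on $A$ and a quasi-isomorphism $f:A\ra\cA$. It works over $R$ because each step lifts a map out of a free module $A^{\otimes m}$ along a surjection. Take $f_1(1)=1$. At each later step the map to be lifted vanishes on tensors containing the unit. These span a direct summand, so we may take the lift to vanish there. Then $A$ and $f$ are strictly unital.

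We use the language of~\cite[Section 10]{KS}. The $A_\infty$ structure is a vector field $Q$ on the algebra of non-commutative power series in coordinates $x_0,\ldots,x_m$ on $A[1]$. A cyclic structure is a constant, non-degenerate, $Q$-invariant cyclic $2$-form. Since $d\geq1$ we have $\Tr(1)=0$, and $\Tr:A\ra R$ is surjective because the pairing is perfect. So we can choose coordinates with $x_0$ dual to the unit and $x_1=\Tr$. Write $x'=(x_1,\ldots,x_m)$. A degree preserving substitution
\begin{equation}\label{eq:subst}
x_i\mapsto x_i+g_i(x')\qquad(0\leq i\leq m),
\end{equation}
with each $g_i$ of order at least two and independent of $x_0$, preserves minimality and strict unitality.

The morphism $f$ is a series $\Phi=x_0\cdot1+\Phi'(x')$ with coefficients in $\cA$. The cyclic $2$-form $\varpi=\Tr(d\Phi\,d\Phi)$ is the pull-back of the constant form which $\Tr$ defines on $\cA$. So it is closed and $Q$-invariant, and its constant term $\varpi_0$ is the perfect pairing. It has the shape
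\[ \varpi=\pm2\,dx_0\,d(\Tr\Phi')+\varpi'(x'),\]
where $\Tr\Phi'=x_1+(\text{higher terms})$. After a substitution~\eqref{eq:subst} we may assume $\Tr\Phi'=x_1$. Then $\varpi-\varpi_0$ involves only the variables $x'$.

Let $\varpi_w$ be the lowest homogeneous term of $\varpi-\varpi_0$, of weight $w\geq3$. It is closed. Contracting it with the Euler field and dividing by $w$ gives a $1$-form $\beta$ in the variables $x'$ with $d\beta=\varpi_w$. Since $\varpi_0$ is perfect over $R$, there is a unique vector field $v$ over $R$ with $\iota_v\varpi_0=\beta$. Its coefficients involve only $x'$. The coefficient of $dx_0$ in $\iota_v\varpi_0$ is $\pm2v(x_1)$, so $v(x_1)=0$.

The substitution $x_i\mapsto x_i-v(x_i)$ is of the form~\eqref{eq:subst} and fixes $x_1$. It removes $\varpi_w$, and afterwards $\varpi-\varpi_0$ still involves only $x'$. These substitutions converge as $w\ra\infty$, and in the limit $\varpi=\varpi_0$. This constant form is the pull-back of the form of $\Tr$, which gives the last assertion.
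\end{proof}

In particular, $A_K$ is a cyclic model which computes the CEI of $(Y_K,\Omega_Y)$.

\section{Comparison with logarithmic forms}\label{sec:log}

In this section we compare the Hochschild homology of the double with logarithmic forms. The essential point is that the error is bounded in terms of $d$ and $\theta$ alone.

\paragraph{{\bf The local comparison.}} For a flat commutative $R$-algebra $O$, the HKR map
\[ a_0\otimes\cdots\otimes a_p\mapsto\frac1{p!}\,a_0\,da_1\cdots da_p\]
is a map of mixed complexes from the Hochschild complex of $O$ over $R$ to $(\Omega^*_{O/R},0,d)$. Let $\Spec O$ be an affine open subset of $Y$. Write $\widetilde\Omega^i$ for the relative logarithmic $i$-forms on its preimage in $\cX\sqcup\cX$. Composing HKR with $\nu^*$ gives a map $HH_i(O/R)\ra\widetilde\Omega^i$.

\begin{Lemma}\label{lem:local}
For every $i$, the kernel of $HH_i(O/R)\ra\widetilde\Omega^i$ is killed by $t^{5(1+2\theta)}$, and its cokernel is killed by $t^{1+\theta}$.
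\end{Lemma}

\begin{proof}
Both modules commute with \'etale base change~\cite{WG}. So we may assume
\[ O=R[x_0,\ldots,x_d,y]/(f_1,f_2),\qquad f_1=x_0\cdots x_r-t,\quad f_2=y(y-\mu).\]
Here we have trivialized $\omega$ so that $\sigma$ is a monomial $\mu$ in $x_0,\ldots,x_r$, and $\mu$ divides $t^\theta$. The Jacobian determinant of $(f_1,f_2)$ with respect to $(x_0,y)$ is
\[ \Delta=x_1\cdots x_r\,(2y-\mu).\]
Since $(2y-\mu)^2=\mu^2$ in $O$, the element $\Delta$ divides $t^{1+2\theta}$.

In characteristic zero, Hochschild homology is the direct sum of the homologies of the exterior powers of the cotangent complex~\cite[Sections 3.5 and 4.5]{Lod}. For our complete intersection, it is therefore the homology of
\[ O[\xi_1,\xi_2]\otimes{\textstyle\bigwedge}(dx_0,\ldots,dx_d,dy),\qquad \partial=\sum_a df_a\wedge\frac{\partial}{\partial\xi_a}.\]
The homology of degree zero in $\xi$ is $\Omega^*_{O/R}$, and HKR is the projection to it. We show that the homology of degree $j\geq1$ in $\xi$ is killed by $\Delta^3$.

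By Cramer's rule there are vector fields $v_1,v_2$ with $v_a(f_a)=\Delta$ and $v_a(f_b)=0$ for $a\neq b$. Put
\[ \kappa=\sum_a\xi_a\iota_{v_a},\qquad E_a=df_a\wedge\iota_{v_a},\qquad E=E_1+E_2.\]
In degree $j$ we have $\partial\kappa+\kappa\partial=E+j\Delta$, so $E$ acts on homology as $-j\Delta$. The operators $E_a$ commute and satisfy $E_a^2=\Delta E_a$. Hence $E(E-\Delta)(E-2\Delta)=0$. It follows that $j(j+1)(j+2)\Delta^3$ kills the homology, as claimed.

It remains to compare $\Omega^i_{O/R}$ with $\widetilde\Omega^i$. Let $N^i$ be the $i$-th exterior power of the free $O$-module on $dx_1,\ldots,dx_d$. The forms $\Delta\,dx_0$ and $\Delta\,dy$ are combinations of $dx_1,\ldots,dx_d$. So the image of $N^i$ in $\Omega^i_{O/R}$ contains $\Delta^2\Omega^i_{O/R}$. The map $N^i\ra\widetilde\Omega^i$ is injective, because it is an isomorphism over $K$ and $N^i$ is torsion free. Hence $\Delta^2$ kills the kernel of $\Omega^i_{O/R}\ra\widetilde\Omega^i$, and $\Delta^5$ kills the kernel in the lemma.

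Finally, the logarithmic $1$-forms have the basis
\[ \frac{dx_1}{x_1},\ldots,\frac{dx_r}{x_r},\;dx_{r+1},\ldots,dx_d,\]
and $x_1\cdots x_r$ divides $t$. The quotient of $\widetilde\Omega^0$ by $O$ is killed by $\mu$. So the image of $N^i$ contains $t^{1+\theta}\widetilde\Omega^i$.
\end{proof}

\paragraph{{\bf The global comparison.}} Let $C$ be the reduced Hochschild complex of the algebra $A$ of Proposition~\ref{prop:darboux}. Let $M$ be the \v Cech complex of the sheaf of mixed complexes $(\Omega^*_{\log},0,d)$ on $\cX\sqcup\cX$, for the cover of Section~\ref{sec:cyclic}. Then
\[ H_*(M)=\Lambda\oplus\Lambda,\qquad H_*(M[[u]])=\Lambda^-\oplus\Lambda^-.\]
The first module is free of finite rank and lies in degrees $[-d,d]$.

\begin{Proposition}\label{prop:global}
There is a morphism $\varphi:C\ra M$ in the derived category of mixed complexes which induces the HKR map over $K$, and which satisfies~\eqref{eq:cone} with $c=6(d+1)(1+2\theta)$.
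\end{Proposition}

\begin{proof}
The mixed complex of a flat dg category over $R$ is Morita invariant and satisfies localization~\cite{Kel1}. It therefore satisfies Zariski descent for perfect complexes, as in~\cite{Kel2}. So $C$ is quasi-isomorphic to the \v Cech complex of the Hochschild complexes of the rings of the affine cover of $Y$. The local maps above define $\varphi$.

By Lemma~\ref{lem:local}, the homology of each local cone is killed by $t^{6(1+2\theta)}$. The cover has $d+1$ members, so the \v Cech spectral sequence of ${\sf Cone}\,\varphi$ has $d+1$ columns. The claim follows.
\end{proof}

\section{Base change}\label{sec:base}

We now combine the previous sections to get a bound which holds for all families, and then improve it by ramification.

\paragraph{{\bf A uniform bound.}} Fix a regular splitting $s$ and classes $\alpha_j\in\Lambda$. Put
\[ I:=\langle \alpha_1u^{k_1},\ldots,\alpha_nu^{k_n}\rangle_g^{X,\Omega,s}\in K.\]

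\begin{Proposition}\label{prop:uniform}
We have $\ord_tI\geq-\big(\theta+48(d+1)^2(1+2\theta)\big)\chi$.
\end{Proposition}

\begin{proof}
Apply Theorem~\ref{thm:estimate} to the algebra of Proposition~\ref{prop:darboux} and the morphism of Proposition~\ref{prop:global}. Use the splitting $s\oplus s$, and place the insertions $\alpha_j$ on the sheet $y=\sigma$. The resulting invariant $I'$ of $(Y_K,\Omega_Y)$ satisfies
\[ \ord_tI'\geq-48(d+1)^2(1+2\theta)\chi.\]
By (C3) and~\eqref{eq:volume}, $I'$ is the invariant of $(X,\pm t^{-\theta}\Omega,s)$. By (C2), $I=\pm t^{-\theta\chi}I'$.
\end{proof}

\paragraph{{\bf Ramified models.}} Write $R_N=\kk[[t^{1/N}]]$, and let $K_N$ be its fraction field.

\begin{Lemma}\label{lem:ramified}
For arbitrarily large $N$, the variety $X\otimes K_N$ has a semistable model $\cX_N$ over $R_N$ with lattices $\Lambda\otimes R_N$ and $\Lambda^-\otimes R_N$, and with $\theta(\cX_N)\leq N\theta$.
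\end{Lemma}

\begin{proof}
For any $N_0$, the scheme $\cX\otimes R_{N_0}$ is toroidal. By the combinatorial part of the semistable reduction theorem~\cite{KKMS}, there are a multiple $N$ of $N_0$ and a projective birational toroidal morphism $\rho:\cX_N\ra\cX\otimes R_N$ with $\cX_N$ semistable. It is an isomorphism over $K_N$.

The logarithmic forms on $\cX_N$ are the pull-backs of those on $\cX$, and $R\rho_*\cO=\cO$. The projection formula and flat base change give the statement about the lattices. In particular, $\Omega$ is still a generator of $H^0(\Omega^d_{\log})$. The inequality $\dv\Omega\leq\theta\dv t$ on $\cX$ pulls back to $\dv\Omega\leq N\theta\dv t^{1/N}$ on $\cX_N$.
\end{proof}

\paragraph{{\bf Proof of Theorems A and B.}} The splitting $s$ is regular for $\cX_N$, and the $\alpha_j$ lie in its lattice. By (C1), the invariant computed over $K_N$ is again $I$. Its order with respect to the parameter $t^{1/N}$ is $N\ord_tI$. Proposition~\ref{prop:uniform} for $\cX_N$ gives
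\[ N\ord_tI\geq-\big(N\theta+48(d+1)^2(1+2N\theta)\big)\chi.\]
Divide by $N$ and let $N\ra\infty$. We obtain
\[ \ord_tI\geq-\big(1+96(d+1)^2\big)\theta\chi\geq-100(d+1)^2\theta\chi.\]
This proves Theorem B. For a Kulikov model $\theta=0$, which proves Theorem A. \qed

\medskip
Regularity can be tested in codimension one, so the result extends to families with several parameters.

\begin{Corollary}\label{cor:base}
Let $O$ be a normal noetherian domain containing $\mathbb{Q}$, for example $\kk[[t_1,\ldots,t_r]]$. Let $X$, $\Omega$, $s$ and the $\alpha_j$ be defined over its fraction field. Suppose that they satisfy the hypotheses of Theorem A at every height one prime of $O$, after completing and extending the residue field to an algebraic closure. Then the invariants lie in $O$.
\end{Corollary}

\begin{proof}
By (C1) and Theorem A, they have non-negative order at every height one prime.
\end{proof}

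\section{CEI at a large complex structure limit}\label{sec:lcsl}

In this section $\kk=\mathbb{C}$, and $X$ is a threefold with $h^{1,0}=h^{2,0}=0$. We apply Theorem A to the potentials used in mirror symmetry.

\paragraph{{\bf The weight splitting.}} The even part of $HH_*(X)$ lies in degree zero. A splitting is unique there, and it is regular and compatible with the pairings for degree reasons. The odd part comes from $\cH:=\mathbb{H}^3(\cX,\Omega^*_{\log})$. In terms of the Hodge filtration $F^\bullet$,
\[ \Lambda^-_{2p-3}=F^p\cH,\qquad \Lambda_{2p-3}=F^p\cH/F^{p+1}\cH.\]

The higher residue pairing is inverse to the Chern character of the diagonal. By Grothendieck--Riemann--Roch it is $\int_Xa\cup b\cup{\sf Td}(X)$, up to signs and powers of $u$ depending on the degrees; compare~\cite{Shk,Ram}. On $H^3$ the Todd class does not contribute. So a regular splitting is the same as a choice of submodules $\cH^p\subset\cH$ such that
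\begin{equation}\label{eq:split}
F^p\cH=\cH^p\oplus F^{p+1}\cH,\qquad \int_X\cH^p\cup\cH^{p'}=0\quad\text{unless } p+p'=3.
\end{equation}

The Gauss--Manin connection $\nabla$ on $\cH$ has a logarithmic pole with nilpotent residue. The weight filtration of the residue, centered at $3$, extends uniquely to a $\nabla$-invariant filtration $W_\bullet$ of $\cH$ by direct summands. We say that $\cX$ is a {\sl large complex structure limit} if the limit mixed Hodge structure is Hodge--Tate. This means that $F^p$ and $W_{2p-2}$ are complementary modulo $t$ for all $p$~\cite{Del}.

In that case put $\cH^p=F^p\cH\cap W_{2p}$. The first condition in~\eqref{eq:split} follows from Nakayama's lemma. The second holds for $p+p'>3$ because $F^p$ and $F^{p'}$ are orthogonal. It holds for $p+p'<3$ because $W_{2p}$ and $W_{2p'}$ are orthogonal. We obtain a regular splitting $s^W$.

\paragraph{{\bf The potentials.}} The line $F^3\cH$ maps isomorphically to $W_6/W_4$, on which $\nabla$ has no pole. Normalize the generator $\Omega$ so that its image there is horizontal. Let $\zeta\in\Lambda_1$ be the class of $\nabla_{t\partial_t}\Omega$. Following the dilaton and divisor equations, one defines
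\[ F_g:=\frac{1}{2g-2}\,\langle\Omega u\rangle_g^{X,\Omega,s^W}\quad(g\geq2),\qquad t\frac{dF_1}{dt}:=\langle\zeta\rangle_1^{X,\Omega,s^W},\]
up to sign conventions; see~\cite[Section 6.3]{AT} and~\cite{ST}.

\begin{Theorem}\label{thm:lcsl}
Let $\cX$ be a Kulikov model which is a large complex structure limit. Then
\[ F_g\in\mathbb{C}[[t]]\quad\text{for all } g\geq2,\qquad F_1\in\mathbb{C}\cdot\log t+\mathbb{C}[[t]].\]
\end{Theorem}

\begin{proof}
The splitting $s^W$ is regular, and $\Omega$ and $\zeta$ lie in $\Lambda$. Apply Theorem A.
\end{proof}

The same expansions hold in any other local parameter, and in particular in the mirror coordinate $q$ when it is one.

\paragraph{{\bf Examples.}} Let $P$ be a smooth projective fourfold with two anticanonical sections $s_0$ and $s_1$. Suppose that $s_0$ defines a reduced simple normal crossing divisor, and that $s_1$ defines a smooth divisor transverse to all its strata. The family $s_0+ts_1=0$ has trivial canonical sheaf. Near its singular points it has the equation $x_1\cdots x_r+tw=0$.

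Blow up the component $x_1=t=0$ of the special fiber. In one chart the equation can be solved for $w$. In the other chart it becomes $x_2\cdots x_r+t'w=0$, with $t=x_1t'$. Repeating this for all components gives a small projective resolution, which is a Kulikov model.

For instance, let $P$ be a crepant projective toric resolution of $\mathbb{P}^4/(\mathbb{Z}/5)^3$, with $s_0=z_1\cdots z_5$ and $s_1=z_1^5+\cdots+z_5^5$. This is the mirror quintic family at its large complex structure limit. So its categorical potentials $F_g$, for all $g\geq2$, are power series in the mirror coordinate.

\end{document}
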